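\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\rad}{\mathfrak{r}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Acal}{\mathcal{A}}
\renewcommand{\Re}{\operatorname{Re}}
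\renewcommand{\Im}{\operatorname{Im}}

\title{Serre's uniformity question for totally real fields\\ and cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove bounds in Serre's open image theorem which do not depend on the degree of the base field. For a non-CM elliptic curve over any totally real field, the exceptional primes are bounded in terms of the height of the curve alone. Over the cyclotomic $\Z_p$-extension of a number field with a real place, they are bounded in terms of the Szpiro ratio. The uniform $abc$ conjecture, with any exponent, therefore implies Serre's uniformity over these infinite extensions. The proof combines a discriminant inequality on $X(N)$, amplified by Hecke operators, with Kato's theorem and a nonvanishing result for twisted L-functions which is uniform in the level.
\end{abstract}

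\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve without complex multiplication over a number field $K$. We call a prime $N$ \emph{exceptional} for $E/K$ if the image of
\[
\rho_{E,N}:\Gal(\Qb/K)\to\Aut(E[N])\cong\GL_2(\F_N)
\]
does not contain $\SL_2(\F_N)$. Serre \cite{Ser72} proved that there are finitely many exceptional primes, and asked whether they can be bounded independently of $E$.

Over $\Q$, the theorems of Mazur \cite{Maz78} and Bilu--Parent \cite{BP11} reduce the question to the rational points of $X_{\rm ns}^+(N)$. Dogra and Le Fourn \cite{DLF} proved that the quadratic Chabauty set of this curve is finite, and Zehavi \cite{Zeh} has since proved finiteness of Chabauty--Kim sets in large depth for all pointed curves of genus at least two over $\Q$. Very recently, Turcas \cite{Tur} deduced from the Bombieri--Lang conjecture a bound on exceptional primes depending only on $[K:\Q]$. Proofs of that conjecture have been announced by Alp\"oge and a collaborator, together with a bound of the form $C[K:\Q]^4$ (see \cite[\S1.4]{Tur}), and by OpenAI \cite{OAI}.

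All these bounds grow with the degree. So do the bounds in terms of the height which come from isogeny estimates \cite{MW93,GR14,LF16}. They do not answer Serre's question over an infinite extension such as the cyclotomic $\Z_p$-extension of $\Q$, where $j(E)$ can have arbitrarily large degree. This is the situation studied here.

Write $h(E)$ for the absolute logarithmic Weil height of $j(E)$ and $\rd K$ for the root discriminant of $K$. Put
\[
\rad(E/K)=\frac1{[K:\Q]}\sum_{\mathfrak l}\log \mathrm N\mathfrak l,\qquad
\sigma(E/K)=\frac{h(E)}{1+\rad(E/K)+\log\rd K},
\]
where $\mathfrak l$ runs over the primes at which every quadratic twist of $E$ has bad reduction. Both numbers depend only on $j(E)$ and $K$, and we call $\sigma(E/K)$ the \emph{Szpiro ratio}. For $x\ge0$ let
\[
\Psi(x)=\exp\big(C_0\,(\log(x+16)\log\log(x+16))^2\big),
\]
where $C_0$ is a sufficiently large effective absolute constant. For a finite set $S$ of primes, $\Q(\mu_{S^\infty})$ is the field generated by the roots of unity whose order has all its prime factors in $S$. The main result of this paper is the following.

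\begin{Theorem}\label{thm1}
\hspace*{\fill}
\begin{enumerate}
\item Let $E$ be a non-CM elliptic curve over a totally real number field of any degree. Every exceptional prime of $E$ is at most $\Psi(h(E))$.
\item Let $F$ be a number field with a real place, $S$ a finite set of primes, and $\Fcal=F\cdot\Q(\mu_{S^\infty})^+$. There is an effective constant $C(F,S)$ such that, for every non-CM elliptic curve $E$ over $\Fcal$, we have $\rho_{E,N}(\Gal(\Qb/\Fcal))=\GL_2(\F_N)$ for all primes
\[
N>\max\big(C(F,S),\Psi(\sigma)\big),
\]
where $\sigma$ is the Szpiro ratio of $E$ over $F(j(E))$.
\end{enumerate}
\end{Theorem}

By the \emph{weak uniform $abc$ conjecture} we mean the conjecture of \cite{GS00} with an arbitrary exponent: there is a constant $A$ such that, for every number field $L$ and every $\lambda\in L\setminus\{0,1\}$,
\begin{equation}\label{abc}
h(\lambda)\le A\Big(1+\log\rd L+\frac1{[L:\Q]}\sum_{\lambda\equiv0,1,\infty\ (\mathrm{mod}\ \mathfrak p)}\log\mathrm N\mathfrak p\Big).
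\end{equation}

\begin{Corollary}\label{corabc}
Assume the weak uniform $abc$ conjecture.
\begin{enumerate}
\item Serre's uniformity question has a positive answer over every field $\Fcal$ as above. In particular it has one over the cyclotomic $\Z_p$-extension of every number field with a real place.
\item The exceptional primes of non-CM elliptic curves over a totally real number field $K$ are bounded in terms of $\rd K$ alone.
\end{enumerate}
\end{Corollary}

\begin{Remark}
\hspace*{\fill}
\begin{itemize}
\item Theorem \ref{thm1} is unconditional and uses none of the announced results. It falls short of unconditional uniformity over $\Fcal$, because we do not bound the Szpiro ratio. For Corollary \ref{corabc} we need \eqref{abc} in unbounded degree, which Vojta's conjecture for points of bounded degree does not provide.
\item Part (1) gives unconditional uniformity for infinite families. An example is the set of non-CM fibres of a non-isotrivial elliptic curve over $\Q(t)$ at the points $t=\zeta+\zeta^{-1}$, with $\zeta$ a root of unity.
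\item Some condition on the field is necessary in part (1), since $N$ is always exceptional over $K(E[N])$.
\item Bounds in terms of the Szpiro ratio go back to the work of Hindry and Silverman on torsion points \cite{HS88}. Over $\Q$ itself, a deduction of Serre's uniformity from a form of $abc$ has been proposed by Hamada (see \cite[\S1.7]{Tur}).
\end{itemize}
\end{Remark}

The proof of Theorem \ref{thm1} has two steps. Let $\theta(K)$ be the proportion of the embeddings of $K$ in $\C$ which are real, and put
\[
\Lambda=\Lambda(N)=\exp\big(\sqrt{\log N}/\log\log N\big).
\]
This function grows faster than any power of $\log N$.

\begin{Theorem}\label{thmheight}
There are effective absolute constants $c>0$ and $N_0$ with the following property. If $N\ge N_0$ is exceptional for a non-CM elliptic curve $E$ over a number field $K$ with $\theta(K)\ge\Lambda^{-c}$, then
\[
h(E)\ge\Lambda^{c}\,\big(1+\rad(E/K)\big).
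\]
\end{Theorem}

\begin{Theorem}\label{thmdegree}
For every number field $F$ and finite set of primes $S$ there is an effective constant $C$ with the following property. If $N>C$ is exceptional for a non-CM elliptic curve $E$ over a number field contained in $F(\mu_{S^\infty})$, then $[\Q(j(E)):\Q]\le N^C$.
\end{Theorem}

In a cyclotomic tower, the second theorem gives $\log\rd F(j(E))\ll\log N$, and the first then shows that the Szpiro ratio is large.

\subsection{Discriminants and Hecke amplification}

The main case of Theorem \ref{thmheight} is that of a totally real point of degree $n$ on $X_{\rm ns}^+(N)$. Up to factors $\log N$, two lower bounds for its height are available.
\begin{itemize}
\item Isogeny estimates give $h(E)\gg N/n$.
\item The real locus of the curve consists of about $N$ geodesics. If $n$ is large, many conjugates of the point are therefore close to each other, and the product formula gives $h(E)\gg n/N$ as long as $n\le N^2$.
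\end{itemize}
Both bounds are trivial when $n$ is close to $N$. To get past this range, we replace the point by its images under many Hecke correspondences. A real elliptic curve has two real isogenies of each odd prime degree, so these images cluster more than random points would. The second bound improves by a factor $\Lambda^{c}$, which is enough.

The same device bounds the conductor. At a prime of bad but potentially good reduction, the point is congruent to a point with $j=0$ or $1728$. The two endomorphisms of each split prime degree then play the role of the two real isogenies.

Bounding heights by the clustering of conjugates is classical (see for instance \cite{BZ01}), and our determinant estimate is in the style of \cite{BP89}. The amplifier is a geometric version of the ones used to produce large values of eigenfunctions at CM points \cite{IS95,Mil10} and of L-functions \cite{Sou08}. For Theorem \ref{thmdegree} we follow Rohrlich's averaging method \cite{Roh84}, and we use the Eichler--Shimura relation and the gonality as in \cite{DKSS}.

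The paper is organised as follows. Section \ref{secdisc} proves the discriminant inequality, and Section \ref{secheight} deduces Theorem \ref{thmheight}. Section \ref{secanalytic} proves the nonvanishing result. Section \ref{sectower} proves Theorem \ref{thmdegree}, Theorem \ref{thm1} and Corollary \ref{corabc}.

\subsection{Notation and conventions}

$\bullet$ $N$ is a prime, assumed larger than a suitable effective constant.

$\bullet$ Implied constants are effective. They are absolute in Sections \ref{secdisc} and \ref{secheight}.

$\bullet$ We fix embeddings of $\Qb$ in $\C$ and in each $\Qb_p$, and normalise $|p|_p=1/p$.

$\bullet$ $Y$ is the smooth curve over $\Z[1/6N]$ classifying pairs $P=(E,\alpha)$, where $\alpha:\F_N^2\to E[N]$ is an isomorphism. It has $N-1$ geometric components, permuted transitively by Galois. We write $j(P)$ and $h(P)$ for $j(E)$ and $h(E)$.

$\bullet$ If $C\subset E$ is a finite subgroup of order prime to $N$, then $P/C$ is $E/C$ with the induced level structure.

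$\bullet$ We use the standard estimate $h(E')\ll h(E)+\log(2m)$ for an isogeny $E\to E'$ of degree $m$.

\section{The discriminant inequality on $Y$}\label{secdisc}

\subsection{Reminders on modular forms of level $N$}

Let $Y'$ be the curve over $\Z[1/6N]$ classifying equations $y^2=x^3+ax+b$ with $4a^3+27b^2=1$, together with a level structure $\alpha$. It is a $\mu_{12}$-torsor over $Y$, and it is finite \'etale over the plane curve $4a^3+27b^2=1$. A modular form is a function on $Y'$. Its value at a point of $Y$ is thus defined up to a root of unity.

For $u\in\F_N^2\setminus\{0\}$, let $(x_u,y_u)$ be the coordinates of $\alpha(u)$. Let $\lambda_i$ be the slope of the chord or tangent through $\alpha(u)$ and $\alpha(iu)$, so that $\lambda_i^2=x_u+x_{iu}+x_{(i+1)u}$, and put
\[
s_u=-\frac1N\sum_{i=1}^{N-2}\lambda_i .
\]
By the addition formula for the Weierstrass $\zeta$-function, $s_u=\zeta(z)-\eta(z)$, where $z$ is a logarithm of $\alpha(u)$ and $\eta$ is the quasi-period map. So the $s_u$ are Hecke's Eisenstein series of weight one. The functions $s_u,x_u,y_u,a,b$ are regular on $Y'$ and have weights $1,2,3,4,6$. We need the following theorem of Khuri-Makdisi.

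\begin{Theorem}[\cite{KM12}]\label{thmKM}
For $w\ge2$, the monomials of degree $w$ in the $s_u$ span $M_w(\Gamma(N))$.
\end{Theorem}

The rules $\vartheta a=18b$ and $\vartheta b=-4a^2$ define a nowhere vanishing vector field on the plane curve, hence on $Y'$. It is a multiple of Serre's derivative, and the classical formulas of \cite{FS82} read
\begin{equation}\label{eqtheta}
\begin{gathered}
\vartheta x_u=6s_uy_u+6x_u^2+4a,\qquad \vartheta y_u=3s_u(3x_u^2+a)+9x_uy_u,\\
\vartheta s_u=-3s_ux_u-3y_u .
\end{gathered}
\end{equation}
For $P\in Y(\Qb)$ and $p\le\infty$, put $\|P\|_p=\max(1,|j(P)|_p)^{1/12}$.

\begin{lemma}\label{lemsize}
There are numbers $A_p\ge1$, with $\log A_p\ll\log N$ and $A_p=1$ for $p\notin\{2,3,N,\infty\}$, such that every monomial $f$ of degree $w$ in the $s_u$ satisfies
\[
|\vartheta^if(P)/i!|_p\le (A_p\|P\|_p)^{w+2i}
\]
if $i=0$ or $p\in\{2,3,N,\infty\}$.
\end{lemma}

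\begin{proof}
We first check that each of the five kinds of generators is bounded by $A_p\|P\|_p$ raised to its weight. For $a$ and $b$ this follows from
\begin{equation}\label{eqab}
j=2^83^3a^3=1728-6^6b^2 .
\end{equation}
For $x_u$ at finite $p$, the $N$-division polynomial is weighted homogeneous, with integer coefficients and leading coefficient $N$. For $x_u$ at infinity, we have $|x_u|\ll N^2/\varpi^2$, where $\varpi$ is the length of the shortest period, and $1/\varpi\ll\max(|a|^{1/4},|b|^{1/6})$. The bounds for $y_u$ and $s_u$ follow from the Weierstrass equation and the definition of $s_u$.

By \eqref{eqtheta}, the derivative of a monomial of weight $w$ in the generators is an integer combination of monomials of weight $w+2$, and the absolute values of the coefficients have sum at most $21w$. It remains to note that $w(w+2)\cdots(w+2i-2)/i!\le4^{w+i}$, that $|i!|_p\ge p^{-i}$ for finite $p$, and to enlarge $A_2,A_3,A_N,A_\infty$.
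\end{proof}

\subsection{Clusters and congruences}

For $\tau$ in the upper half-plane and $g\in\GL_2(\F_N)$, let $P(\tau,g)\in Y(\C)$ be the curve $\C/(\Z+\tau\Z)$ with the basis $(1/N,\tau/N)$ of its $N$-torsion, transformed by $g$.

\begin{Definition}
\hspace*{\fill}
\begin{itemize}
\item A \emph{cluster} is a finite set of points $P(\tau,g)$, with $g$ fixed and $\tau$ in a hyperbolic disc of radius $1/10$.
\item Let $\ell\nmid6N$, $P\in Y(\Qb)$ and $Z\subset Y(\Qb)$. Then $\iota_\ell(P,Z)$ is the largest value of $-\log|\pi|_\ell$ such that $P$ lies in $Y(\overline\Z_\ell)$ and is congruent modulo $\pi\in\overline\Z_\ell$ to a point of $Z$. It is $0$ if there is no such $\pi$.
\end{itemize}
\end{Definition}

\begin{Proposition}\label{propdisc}
Let $\Sigma$ and $Z$ be disjoint finite Galois-stable subsets of $Y(\Qb)$, and suppose that the points of $Z$ have integral $j$-invariant. Let $h_\Sigma,h_Z\ge\log N$ be upper bounds for the heights of their points. Let $\mu\ge1$ be an integer, and let $\Sigma_1,\Sigma_2,\dots$ be disjoint clusters contained in $\Sigma$. Then
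\[
\sum_i|\Sigma_i|^2+\mu\sum_{\ell\nmid6N}\sum_{P\in\Sigma}\iota_\ell(P,Z)\ll \nu\,|\Sigma|\,h_\Sigma+\mu(\nu+\mu)\,|Z|\,h_Z,
\]
where $\nu=1+(|\Sigma|+\mu|Z|)/N^4$.
\end{Proposition}

\begin{proof}
\emph{The determinant.} Put $M=|\Sigma|+\mu|Z|$. The divisor $\Sigma+\mu Z$ has degree $M/(N-1)$ on each component of $Y$. On the compactification $X(N)$ of a component, the Hodge bundle $\omega$ has degree $N(N^2-1)/24$, and $2\deg\omega$ exceeds the degree of the canonical bundle. Choose an integer $w\ll\nu$ with $(w-2)\deg\omega\ge M/(N-1)$. By Riemann--Roch, the linear forms
\[
f\mapsto f(P)\quad(P\in\Sigma),\qquad f\mapsto\vartheta^if(Q)/i!\quad(Q\in Z,\ 0\le i<\mu)
\]
attached to the points of one component are independent on $M_w(\Gamma(N))$. By Theorem \ref{thmKM}, evaluating them on suitable monomials in the $s_u$ gives an invertible matrix, with one row for each linear form.

Let $\Delta\in\Qb^*$ be the product of these determinants over all components. The monomials are defined over $\Q$, and $\Sigma$ and $Z$ are Galois-stable. So every conjugate of $\Delta$ is a product of the same shape, and the bounds below apply to all conjugates. Put
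\[
B_p=w\sum_{P\in\Sigma}\log(A_p\|P\|_p)+\mu(w+2\mu)\sum_{Q\in Z}\log(A_p\|Q\|_p).
\]
By Galois stability, $\sum_{p\le\infty}B_p\ll\nu|\Sigma|h_\Sigma+\mu(\nu+\mu)|Z|h_Z$. For $p\mid 6N$, Lemma \ref{lemsize} gives $\log|\Delta|_p\le B_p$.

\emph{The primes $\ell\nmid6N$.} For $Q\in Z$, choose an \'etale coordinate $t$ on $Y'$ over $\overline\Z_\ell$ which vanishes at the lift of $Q$. Each monomial has a Taylor expansion in $t$ with integral coefficients, and $\vartheta$ is a unit times $d/dt$. The rows attached to $Q$ are therefore obtained from the rows of the first $\mu$ Taylor coefficients by a triangular matrix with units on the diagonal. We may replace the former by the latter without changing $|\Delta|_\ell$.

Suppose that $P\in\Sigma$ is congruent to $Q$ modulo $\pi$, with $|\pi|_\ell<1$. The two points lie on the same component. As $Y'\to Y$ is finite \'etale, a lift of $P$ is congruent to the lift of $Q$, so $|t(P)|_\ell\le|\pi|_\ell$. Subtracting a combination of the rows of $Q$ makes the row of $P$ divisible by $\pi^\mu$. Hence
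\[
\log|\Delta|_\ell\le B_\ell-\mu\sum_{P\in\Sigma}\iota_\ell(P,Z).
\]

\emph{The infinite place.} Consider a cluster with $s$ points. After changing $g$, its centre lies in the standard fundamental domain. Identify the concentric hyperbolic disc of radius $1$ with the unit disc $|z|<1$. The points of the cluster then have $|z_P|\le1/e$. On this disc $\Im\tau\ge1/4$, so our monomials, evaluated on the lattice $\Z+\tau\Z$, are bounded by $O(N)^w$. By Cauchy's estimates, the row of $P$ has the form
\[
\delta_P^w\sum_{m\ge0}z_P^m\,c_m,\qquad|\delta_P|\ll\|P\|_\infty,
\]
where the rows $c_m$ depend only on the cluster and have entries bounded by $O(N)^w$. Here $\delta_P$ is the factor which rescales the lattice to a point of $Y'$.

Expand $\Delta$ by multilinearity. Only terms with distinct exponents $m_1,\dots,m_s$ within each cluster survive, and the sum of $e^{-m_1-\dots-m_s}$ over such tuples is at most $2\,s!\,e^{-s(s-1)/2}$. Thus
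\[
\log|\Delta|_\infty\le B_\infty+O(Mw\log N+M\log M)-\tfrac12\sum_i|\Sigma_i|^2 .
\]
Since $\log M\ll\nu\log N$, the product formula finishes the proof.
\end{proof}

\section{Proof of the lower bound for the height}\label{secheight}

\subsection{First reductions}

Let $N$ be exceptional for the non-CM curve $E/K$, and write $h=h(E)$. Fix a basis $\alpha$ of $E[N]$. If the image of $\rho_{E,N}$ lies in a Borel subgroup, let $H$ be this subgroup and put $\kappa=1$. Otherwise, let $H$ be the group generated by the image and the scalars, and put $\kappa=N$. In the second case, Dickson's classification \cite[\S2]{Ser72} shows that $|H|$ is prime to $N$, and that $H$ lies in the normaliser of a Cartan subgroup or has projective image of order at most $60$. In both cases
\begin{equation}\label{eqH}
\kappa|H|\ll N^3 .
\end{equation}

\begin{lemma}\label{lemgroup}
For a non-scalar semisimple $s\in\GL_2(\F_N)$, the number of $g$ with $g^{-1}sg\in H$ is $O(\kappa|H|)$.
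\end{lemma}

\begin{proof}
The centraliser of $s$ has order less than $N^2$. A Borel subgroup contains at most $2N$ conjugates of $s$. In general each coset of the scalars contains at most two conjugates of $s$, so $H$ contains at most $2|H|/(N-1)$.
\end{proof}

The image $\xi$ of $(E,\alpha)$ in $Y/H$ is $K$-rational. We replace $K$ by $\Q(\xi)$, and $E$ by a curve over $\Q(\xi)$ with the same $j$-invariant. Since $-1\in H$, the Galois image still lies in $H$. Neither $\theta(K)$ nor $\rad(E/K)$ decreases. Put
\[
n=[K:\Q],\qquad\rho=n/\kappa,
\]
and let $\Sigma_0\subset Y(\Qb)$ be the preimage of the Galois orbit of $\xi$. Then
\begin{equation}\label{eqSigma0}
|\Sigma_0|=\tfrac12n|H|=\tfrac12\rho\,\kappa|H|\ll\rho N^3 .
\end{equation}

We use one isogeny estimate, due to Le Fourn \cite[Theorem 5.2]{LF16} and based on \cite{GR14}. If the mod $N$ image of a non-CM curve over a field of degree $n$ lies in the normaliser of a Cartan subgroup, then $N\ll n(\max(h_F,1)+\log n)$, where $h_F\ll h+1$ is the stable Faltings height. When $\kappa=N$, this applies after an extension of degree at most $60$. Therefore
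\begin{equation}\label{eqisog}
1/\rho\ll h+\log N,
\end{equation}
which is trivial when $\kappa=1$ or $n\ge N$.

We say that we are in the \emph{small degree case} if $\rho\le N^{1/2}$, and in the \emph{large degree case} otherwise.

\subsection{Construction of the amplifier}

Suppose first that we are in the small degree case, and put $L=(\log N)^3$.

\begin{lemma}\label{lemprimes}
There is a set $\Pcal$ of $r\gg L/\log L$ primes in $[L,2L]$, all congruent to $1$ modulo $12$, with the following property. If two conjugates of $E$ are linked by an isogeny whose degree has all its prime factors in $\Pcal$, then they have the same $j$-invariant.
\end{lemma}

\begin{proof}
For a prime $q$, let $\Gamma_q$ be the set of $\gamma\in\Gal(\Qb/\Q)$ such that $E$ and $E^\gamma$ are linked by an isogeny of degree prime to $q$. It is a subgroup. As $E$ has no CM, the intersection of all the $\Gamma_q$ is the stabiliser of $j(E)$, which has index at most $n\le N^{3/2}$. So this stabiliser is already the intersection of $O(\log N)$ of the $\Gamma_q$. Remove the corresponding primes from the primes congruent to $1$ modulo $12$ in $[L,2L]$.
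\end{proof}

Let $e_i$ be the $i$-th elementary symmetric function of the numbers $q+1$, for $q\in\Pcal$. Define
\[
k=\Big\lfloor\frac{\log N}{100\log\log N}\Big\rfloor,\qquad t=\Big\lfloor\sqrt{\frac{kr}{18L}}\Big\rfloor,
\]
\[
U=e_k,\qquad V=e_{k-t},\qquad W=2^t\binom{r-k+t}{t},\qquad G=\frac{VW^2}{U}.
\]
The number $G$ is the gain of the amplifier.

\begin{lemma}\label{lemgain}
We have $U\le N^{1/10}$ and $G\ge\Lambda^{c_1}$, with $c_1>0$ absolute.
\end{lemma}

\begin{proof}
We have $e_1\le3Lr\le3L^2$, so $U\le e_1^k\le N^{1/10}$. Next, $t\le k/2$ and $k\le r/2$. From $ie_i\le e_{i-1}e_1$ we get $U/V\le(6Lr/k)^t$. Also $W\ge(r/t)^t$. Thus
\[
G\ge\Big(\frac{kr}{6Lt^2}\Big)^t\ge3^t,
\]
and $t\gg\sqrt{\log N}/\log\log N$.
\end{proof}

In the large degree case no amplification is needed. We then take $\Pcal=\emptyset$, $k=t=0$ and $U=V=W=G=1$. What follows applies to both cases.

Say that a subgroup of an elliptic curve has \emph{length} $i$ if its order is a product of $i$ distinct primes of $\Pcal$. Let
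\[
\Sigma=\{P/C:\ P\in\Sigma_0,\ C\text{ of length }k\}.
\]
This set is Galois-stable, and its points have height $O(h+\log N)$.

\begin{lemma}\label{lemdistinct}
For $P\in\Sigma_0$ and $C$ of any length, the point $P/C$ determines $P$ and $C$. In particular $|\Sigma|=U|\Sigma_0|$.
\end{lemma}

\begin{proof}
If $P/C=P'/C'$, then $j(P)=j(P')$ by Lemma \ref{lemprimes}. The two quotient maps are then cyclic isogenies between the same two non-CM curves, so they agree up to sign. Hence $C=C'$ and $P=P'$.
\end{proof}

We will use the following count twice. Suppose that, on some elliptic curve, two of the $q+1$ subgroups of order $q$ have been singled out for each $q\in\Pcal$. Call a subgroup \emph{special} if all its subgroups of prime order are among them, and \emph{generic} if none is. Then:
\begin{itemize}
\item[(a)] there are at least $(1-2/L)^kV\ge V/2$ generic subgroups $C$ of length $k-t$;
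\item[(b)] for each such $C$, there are exactly $W$ special subgroups $A$ of length $t$ and of order prime to $|C|$;
\item[(c)] the sum $A+C$ has length $k$ and determines $A$ and $C$.
\end{itemize}
In particular $U\ge VW/2\ge V$ in the small degree case.

\subsection{The real places}

\begin{Proposition}\label{propreal}
If $\theta=\theta(K)\ge\Lambda^{-c_1/8}$, then $h\ge\Lambda^{c_1/4}$.
\end{Proposition}

\begin{proof}
We may assume that $h\le N$. Then at most $n/N$ embeddings of $K$ have $\log|j|>N^2$. Call $P\in\Sigma_0$ \emph{good} if it lies above a real embedding of $K$ and $\log|j(P)|\le N^2$. There are at least $\theta|\Sigma_0|/2$ good points.

Let $\mathcal R$ be the set of points $P(\tau,g)$ such that
\[
\Re\tau\in\{0,1/2\},\qquad N^{-3}\le\Im\tau\le N^3,
\]
and such that the matrix of complex conjugation on the $N$-torsion, in the given basis, lies in $H$. The last condition depends only on $g$ and $\Re\tau$. By Lemma \ref{lemgroup}, $\mathcal R$ is a union of
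\[
B\ll\kappa|H|\log N
\]
arcs of hyperbolic length at most $1/10$, on each of which $g$ and $\Re\tau$ are constant.

A good point $P$ has underlying curve $\C/\Omega$, with $\Omega$ stable under complex conjugation, and conjugation acts on its $N$-torsion through $H$. For $q\in\Pcal$ we single out the two eigenlines of conjugation on the $q$-torsion.

We claim that $P/A\in\mathcal R$ if $A$ is special of length $t$. Indeed, the lattice of $P/A$ is again stable under conjugation, which acts on the $N$-torsion by the same matrix. Such a lattice is a real multiple of $\Z+\tau\Z$ with $\Re\tau\in\{0,1/2\}$. For $\Omega$ itself, the bound on $j(P)$ gives $N^{-2}\ll\Im\tau\ll N^2$. Passing to $P/A$ changes $\Im\tau$ by a factor at most $|A|\le N^{1/10}$, which proves the claim.

Fix a product $m$ of $k-t$ distinct primes of $\Pcal$. Consider the points $P/A$ with $P$ good and $A$ special, of length $t$ and of order prime to $m$. They are distinct by Lemma \ref{lemdistinct}, and there are at least $\theta|\Sigma_0|W/2$ of them. Assign each one to an arc containing it. If the arcs receive $s_1,\dots,s_B$ points, then
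\[
s_1^2+\dots+s_B^2\ge\frac{(\theta|\Sigma_0|W)^2}{4B}.
\]

Along an arc, the subgroups $C$ of order $m$ are identified with each other by means of the basis $(1,\tau)$, and the generic ones correspond. Taking the quotient by such a $C$ acts on $\tau$ by a fixed hyperbolic isometry and on $g$ by a fixed matrix. It therefore sends the $s_i$ points on the arc to a cluster of $s_i$ points of $\Sigma$.

Now let $m$, the arc and the generic subgroup $C$ vary. The resulting clusters are disjoint, by (c) and Lemma \ref{lemdistinct}. By (a) and \eqref{eqSigma0}, they satisfy
\[
\sum_i|\Sigma_i|^2\ge\frac{V(\theta|\Sigma_0|W)^2}{8B}\gg\frac{\theta^2G\rho}{\log N}\,|\Sigma| .
\]
Proposition \ref{propdisc}, with $Z=\emptyset$, gives
\[
h+\log N\gg\frac{\theta^2G\rho}{(1+U\rho/N)\log N}.
\]

In the large degree case, the right-hand side is $\gg\theta^2N^{1/2}/\log N$. In the small degree case we have $U\rho\le N$, and multiplying by \eqref{eqisog} gives
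\[
(h+\log N)^2\gg\theta^2G/\log N\ge\Lambda^{3c_1/4}/\log N .
\]
In both cases $h\ge\Lambda^{c_1/4}$ for large $N$.
\end{proof}

\subsection{The primes of bad reduction}

The next proposition needs no hypothesis on $K$.

\begin{Proposition}\label{propcond}
We have $\rad(E/K)\ll\Lambda^{-c_1/2}(h+\log N)\log N+(\log N)^3$.
\end{Proposition}

\begin{proof}
The primes of $K$ dividing $6N$ or lying above $\Pcal$ contribute $O(L)$ to $\rad(E/K)$. We leave them aside.

\emph{Poles of $j$.} Suppose that $v_{\mathfrak l}(j(E))<0$ is not divisible by $N$. By the theory of the Tate curve, inertia at $\mathfrak l$ contains a transvection with fixed line $\mu_N$. So $H$ is a Borel subgroup, and the quotient $E'$ of $E$ by the stable line has $v_{\mathfrak l}(j(E'))=Nv_{\mathfrak l}(j(E))$. Hence each pole of $j(E)$ is a pole of order at least $N$ of $j(E)$ or of $j(E')$. These primes contribute $O((h+\log N)/N)$.

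\emph{Potentially good reduction.} Let $\rad'$ be the contribution of the remaining primes. Let $Z_0\subset Y(\Qb)$ be the set of $(E_0,\alpha_0)$ with $j(E_0)\in\{0,1728\}$ and $\alpha_0^{-1}\Aut(E_0)\alpha_0\subset H$, and put
\[
Z=\{Q/C:\ Q\in Z_0,\ C\text{ of length }k-t\}.
\]
This is a Galois-stable set of CM points of height $O(\log N)$. By Lemma \ref{lemgroup},
\begin{equation}\label{eqZ}
|Z|\ll V\kappa|H|\ll V|\Sigma_0|/\rho .
\end{equation}

Let $\mathfrak l\mid\ell$ be a prime counted in $\rad'$, with ramification index $e$ and residue degree $f$. There are $ef|\Sigma_0|/n$ points $P\in\Sigma_0$ lying above embeddings $K\to\Qb_\ell$ which induce $\mathfrak l$. Fix one of them, and let $\widetilde E$ be the good reduction of its curve over $\overline\Z_\ell$.

By \cite[\S2]{ST68}, inertia acts on $E[N]=\widetilde E[N]$ through a subgroup $\Phi\subset\Aut(\widetilde E)$. No quadratic twist has good reduction, so $\Phi\not\subset\{\pm1\}$. As $\ell\ge5$, it follows that $j(\widetilde E)\in\{0,1728\}$ and $\Aut(\widetilde E)=\pm\Phi$. In particular $\Aut(\widetilde E)$ acts through $H$. By \eqref{eqab}, one of $a(P)$, $b(P)$ is divisible by an element $\pi$ with $|\pi|_\ell=\ell^{-1/(3e)}$. By Hensel's lemma, $P$ is congruent modulo $\pi$ to a point $Q=(E_0,\alpha_0)$ with $j(E_0)\in\{0,1728\}$. Since $\Aut(E_0)=\Aut(\widetilde E)$, we have $Q\in Z_0$.

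For $q\in\Pcal$ we have $q\equiv1\pmod{12}$, so $\Aut(E_0)$ has exactly two eigenlines on $E_0[q]$, and we single them out. If $A$ is special, then $\Aut(E_0)$ acts on $E_0/A$, so $Q/A\in Z_0$. Reduction identifies the subgroups of order prime to $\ell$ of the curves of $P$ and $Q$, and taking quotients by them preserves congruences. Thus, for $A$ and $C$ as in (a) and (b),
\[
P/(A+C)\equiv (Q/A)/C\pmod\pi,\qquad (Q/A)/C\in Z .
\]
Each $P$ gives in this way at least $VW/2$ points of $\Sigma$, and different $P$ give different points. Summing over $P$ and $\mathfrak l$, we get
\[
\sum_{\ell}\sum_{P\in\Sigma}\iota_\ell(P,Z)\ge\tfrac16\,VW\,|\Sigma_0|\,\rad' .
\]
Proposition \ref{propdisc}, together with \eqref{eqH}, \eqref{eqSigma0} and \eqref{eqZ}, now gives for every $\mu\ge1$
\[
\rad'\ll\frac{\nu U}{\mu VW}(h+\log N)+\frac{\nu+\mu}{W}\cdot\frac{\log N}{\rho},\qquad\nu\ll1+\frac{U\rho+\mu V}{N}.
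\]

In the small degree case, take $\mu=\lceil\sqrt{U/V}\rceil$. Then $\nu\ll1$, and both $U/(\mu VW)$ and $\mu/W$ are $O(G^{-1/2})$. By \eqref{eqisog},
\[
\rad'\ll G^{-1/2}(h+\log N)\log N .
\]
In the large degree case, take $\mu=\lceil\rho N^{-1/4}\rceil\ge N^{1/4}$. Then $\nu\ll\mu N^{-1/4}$, and $\rad'\ll N^{-1/4}(h+\log N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmheight}]
Take $c=c_1/8$. Proposition \ref{propreal} gives $h\ge\Lambda^{2c}$. Proposition \ref{propcond} then gives $1+\rad(E/K)\ll\Lambda^{-2c}(\log N)^3h$, and the right-hand side is $o(\Lambda^{-c}h)$.
\end{proof}

\section{Proof of the analytic part}\label{secanalytic}

In this section we make Rohrlich's theorem uniform in the level. Implied constants depend only on $S$, and $e(x)=\exp(2\pi ix)$.

\begin{Proposition}\label{proprohrlich}
There is an effective $B=B(S)$ with the following property. Let $N\notin S$, and let $f=\sum a_ne(nz)$ be a newform of weight $2$, trivial character and level $M\in\{N,N^2\}$. Let $\chi$ be a primitive Dirichlet character whose conductor $q>N^B$ has all its prime factors in $S$. Then $L(f,\chi,1)\ne0$.
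\end{Proposition}

\begin{proof}
Suppose that $L(f,\chi,1)=0$.

\emph{Galois conjugates.} By Shimura's theorem \cite{Shi77}, the L-value also vanishes for every conjugate of $\chi$ over the coefficient field of $f$. This field has degree at most $N^2$, so its absolute Galois group has image $\Gamma\subset\widehat\Z^*$ of index at most $N^2$.

Let $T$ be the torsion subgroup of $\prod_{p\in S}\Z_p^*$. For $p\in S$, choose a power $d_p\ll N^2$ of $p$, divisible by $p^2$ and by the $p$-part of $|T|$, such that $1+d_p\Z_p\subset\Gamma$. Put $d=\prod d_p$ and $q'=q/(q,d)$. Let $\chi_p$ be the component of $\chi$ of $p$-power order. The characters $\chi_p^{d_p}$ generate the group of all characters $\psi$ modulo $q'$ which are trivial on $T$. Each $\chi\psi$ is a $\Gamma$-conjugate of $\chi$, so it is primitive modulo $q$ and $L(f,\chi\psi,1)=0$.

Put $\lambda(x)=2\pi\int_0^\infty f(x+iy)\,dy$. By Birch's formula, $\sum_a\overline{\chi\psi}(a)\lambda(a/q)=0$ for all these $\psi$. Let $\Acal\subset(\Z/q\Z)^*$ be the preimage of the image of $T$ in $(\Z/q'\Z)^*$, so that $|\Acal|\ll d$. Orthogonality of the $\psi$ gives
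\begin{equation}\label{eqsymbols}
\sum_{a\in\Acal}\overline\chi(a)\lambda(ab/q)=0\qquad\text{for all }b\in(\Z/q\Z)^* .
\end{equation}

\emph{Splitting of the integral.} Cut the integral defining $\lambda$ in two, and apply the Atkin--Lehner involution to the lower part. For $XX'=Mq^2/4\pi^2$ this gives the standard formula
\[
\lambda(a/q)=\sum_{n\ge1}\frac{a_n}n\,e\Big(\frac{an}q\Big)\exp\Big(-\frac nX\Big)\pm\sum_{n\ge1}\frac{a_n}n\,e\Big(-\frac{n\overline{aM}}q\Big)\exp\Big(-\frac n{X'}\Big),
\]
where $\overline{aM}$ is the inverse of $aM$ modulo $q$ and the sign depends only on $f$. Take $X=q^{3/2}$, so that $X'\le N^2q^{1/2}$. Multiply \eqref{eqsymbols} by $e(-b/q)$ and sum over $b$. We obtain
\[
\sum_{a\in\Acal}\overline\chi(a)\sum_{n\ge1}\frac{a_n}n\Big(c_q(an-1)\exp(-n/X)\pm \mathrm{Kl}(1,n\overline{aM};q)\exp(-n/X')\Big)=0,
\]
where $c_q$ is the Ramanujan sum and $\mathrm{Kl}$ is the Kloosterman sum.

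\emph{Estimates.} The sum $c_q(m)$ vanishes unless $m$ is divisible by $q/\prod_{p\mid q}p$, hence by $q'$. In the term $n=1$ of the first part, we may therefore extend the sum over $a$ to all of $(\Z/q\Z)^*$. It becomes the squared modulus of a Gauss sum, and this term equals $q\exp(-1/X)$.

Any other $n$ which contributes to the first part lies in one of at most $|T|$ classes modulo $q'$. It satisfies $n^{|T|}\equiv1\pmod{q'}$, so $n\ge q'^{1/|T|}$. We also have $|a_n|\ll n^{3/5}$ and $|c_q|\le q$, and the Weil bound gives $\mathrm{Kl}(1,m;q)\ll q^{3/5}$. After dividing by $q$, we find
\[
1\ll d\,\big(q'^{-2/(5|T|)}+X^{3/5}/q'+X'^{3/5}q^{-2/5}\big).
\]
Here $q'\ge q/d$ and $d\ll N^{2|S|}$. Moreover $X^{3/5}=q^{9/10}$ and $X'^{3/5}q^{-2/5}\le N^{6/5}q^{-1/10}$. Hence $q\le N^B$ for a suitable $B$.
\end{proof}

\section{Proof of the results in cyclotomic towers}\label{sectower}

\subsection{Bounding the degree}

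\begin{proof}[Proof of Theorem \ref{thmdegree}]
Put $\Omega=\Q(\mu_{S^\infty})$ and $d=[F:\Q]$. Let $\ell$ be the least odd prime outside $S$. We may assume that $N$ is larger than $\ell$ and unramified in $F\Omega$. Inertia above $N$ then contains an element of projective order $\gg N$, by the local argument of \cite[\S8.4]{Ser81}. This excludes the projective images $A_4$, $S_4$ and $A_5$. So $E$ defines a non-CM point $\xi\in X(F\Omega)$, where $X$ is $X_0(N)$, $X_{\rm s}^+(N)\cong X_0^+(N^2)$ or $X_{\rm ns}^+(N)$.

The Jacobian $J$ of $X$ is isogenous over $\Q$ to a product of abelian varieties $A_f$, with $f$ as in Proposition \ref{proprohrlich}. For $X_{\rm ns}^+(N)$ this is Chen's theorem \cite{Che98}. By Kato's theorem \cite[Corollary 14.3]{Kat04}, if $L(A_f,\chi,1)\ne0$, then the $\chi$-part of the Mordell--Weil group of $A_f$ over any abelian number field has rank zero. Let $m\le N^{B|S|}$ be the least common multiple of the integers up to $N^B$ with all their prime factors in $S$. Proposition \ref{proprohrlich} gives
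\begin{equation}\label{eqrank}
J(\Omega)\otimes\Q=J(\Q(\mu_m))\otimes\Q .
\end{equation}

Let $D$ be the sum of the conjugates of $\xi$ over $\Omega$. It has degree at most $d$. Take $\gamma\in\Gal(\Omega/\Q(\mu_m))$ and put $\delta=\gamma D-D$. A positive multiple of $D$ differs from a divisor of degree zero by a $\Q$-rational divisor. So \eqref{eqrank} shows that the class of $\delta$ in $J(\Omega)$ is torsion. We claim that $\delta=0$.

Let $\varphi\in\Gal(\Omega/\Q)$ be the Frobenius at $\ell$. By the Eichler--Shimura relation, the class of the divisor
\[
\delta'=(\varphi^2-T_\ell\,\varphi+\ell)\,\delta
\]
reduces to zero at a place above $\ell$. Reduction is injective on torsion, because $\ell$ is odd and unramified in $\Omega$. So $\delta'$ is principal. It is a difference of effective divisors of degree at most $(2\ell+2)d$, while the gonality of $X$ is at least $7N/800$ by \cite{Abr96}. Hence $\delta'=0$ for large $N$.

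Suppose that $\delta\ne0$. The operator $\varphi$ commutes with $T_\ell$, and some power of it fixes $\delta$. Projecting $\delta$ to an eigenspace of $\varphi$, we obtain a nonzero divisor with complex coefficients, supported on non-CM points, which is an eigenvector of $T_\ell$. On the non-CM points of $X$, however, $T_\ell$ is the adjacency operator of a disjoint union of $(\ell+1)$-regular trees. Such an operator has no eigenvector of finite support: evaluate it at an outer neighbour of a vertex of the support farthest from a chosen root. This proves the claim.

Thus $D$ is defined over $\Q(\mu_m)$, and $[\Q(\xi):\Q]\le dm\le dN^{B|S|}$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $C_0$ is large enough, then $\Psi(0)\ge N_0$, and $\Lambda^{c/2}\le x$ implies $N\le\Psi(x)$. Part (1) therefore follows from Theorem \ref{thmheight} with $\theta(K)=1$.

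For part (2), let $K=F(j(E))$, and let $E_0/K$ be a curve with the same $j$-invariant. Suppose that $N$ is large in terms of $F$ and $S$, and that $\rho_{E,N}$ is not surjective over $\Fcal$. Its determinant is surjective, because $N$ is unramified in $\Fcal$. The extension $\Fcal/K$ is abelian, $E$ is a quadratic twist of $E_0$, and $\SL_2(\F_N)$ is perfect. Hence $N$ is exceptional for $E_0/K$.

By Theorem \ref{thmdegree}, $\log[K:\Q]\ll_{F,S}\log N$. The field $K$ is unramified outside a set of primes depending only on $F$ and $S$. The usual bound $e-1+v(e)$ for the exponent of the different thus gives $\log\rd K\ll_{F,S}\log N$. Every extension to $K$ of a real embedding of $F$ is real, so $\theta(K)\ge1/[F:\Q]$. Theorem \ref{thmheight} applies, and
\[
\sigma(E_0/K)\ge\frac{\Lambda^c}{1+\log\rd K}\ge\Lambda^{c/2}
\]
once $N>C(F,S)$. Hence $N\le\Psi(\sigma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corabc}]
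We first check that \eqref{abc} bounds the Szpiro ratio of every non-CM curve $E/K$. Let $L=K(E[2])$ and let $\lambda\in L$ be a Legendre parameter of $E$. Then $h(E)\le6h(\lambda)+O(1)$. The odd primes at which $\lambda\equiv0,1,\infty$ are poles of $j(E)$, so they lie above primes counted in $\rad(E/K)$. The extension $L/K$ has degree at most $6$ and is unchanged by quadratic twists. It is therefore unramified at the odd primes not counted in $\rad(E/K)$, and
\[
\log\rd L\le\log\rd K+\rad(E/K)+O(1).
\]
So $\sigma(E/K)\le\sigma_0$ for a constant $\sigma_0$ depending only on $A$.

Part (1) now follows from Theorem \ref{thm1}(2). For part (2), Theorem \ref{thmheight} shows that an exceptional prime $N\ge N_0$ satisfies $\Lambda^c\le\sigma_0(1+\log\rd K)$.
\end{proof}

\end{document}
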